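\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\bbZ{\mathbb Z}
\newcommand\fb{\mathfrak b}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fk{\mathfrak k}
\newcommand\fm{\mathfrak m}
\newcommand\fs{\mathfrak s}
\newcommand\fu{\mathfrak u}
\newcommand\fz{\mathfrak z}
\newcommand\fso{\mathfrak{so}}
\newcommand\fsu{\mathfrak{su}}
\newcommand\fsp{\mathfrak{sp}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\fspin{\mathfrak{spin}}
\newcommand\id{\mathrm{id}}
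\newcommand\tr{\operatorname{tr}}

\begin{document}

\title{Jet-determination of homogeneity of Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq4$ we construct an infinite-dimensional family of pairwise non-isometric metrics on the $n$-torus, none of them locally homogeneous, whose curvature tensors and first $n-4$ covariant derivatives are the same at all points. This disproves Gromov's finite-dimensionality conjecture for compact curvature homogeneous manifolds and answers a question of Gilkey. Conversely, we prove that $n-1$ derivatives of curvature always detect local homogeneity.
\end{abstract}
\maketitle

\section{Introduction}

If the curvature of a Riemannian manifold looks the same at all points, one may ask whether local isometries carry any point to any other. The answer depends on how many derivatives of the curvature are compared.

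\begin{defn}
A Riemannian manifold $M$ is \emph{$k$-curvature homogeneous} if every point has an orthonormal frame in which $R,\nabla R,\dots,\nabla^kR$ have the same components. This list of components is the \emph{model}. We denote by $k_n$ the least $k$ such that every $k$-curvature homogeneous Riemannian $n$-manifold is locally homogeneous.
\end{defn}

Since $\mathrm O(n)$ is compact, $k$-curvature homogeneity is equivalent to the constancy of all scalar invariants of $R,\dots,\nabla^kR$. Singer \cite{Sin} proved that $k_n$ is finite, with a bound quadratic in $n$. His argument counts the terms of a decreasing chain of subalgebras of $\fso(n)$. Gromov \cite{Gro} observed that such chains have length at most about $3n/2$. The longest one has length $n+\lfloor n/4\rfloor-1$ by work of Burness--Liebeck--Shalev \cite{BLS}, so counting alone can go no further.

For $k=0$, many non-homogeneous examples are known, starting with those of Sekigawa and Takagi; see \cite{BKV} for a survey. Kowalski--Tricerri--Vanhecke \cite{KTV} deformed solvable groups into non-compact examples depending on arbitrary functions. Compact examples are rare, the best known being the isoparametric hypersurfaces of Ferus--Karcher--M\"unzner \cite{FKM}. \emph{Gromov's conjecture} asserts that on a compact manifold, the $0$-curvature homogeneous metrics with a given model form a finite-dimensional space modulo diffeomorphisms \cite{TV,VZ}.

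For $k\geq1$, non-homogeneous examples of every order exist in indefinite signature \cite{Gil}. In the Riemannian case, Meusers \cite{Meu} found homogeneous spaces for which Singer's chain is arbitrarily long. However, \emph{Gilkey's question} \cite[Question 3.8]{BMMT}, whether every $1$-curvature homogeneous Riemannian manifold is locally homogeneous, has to our knowledge remained open.

We settle both problems in the negative.

\begin{thm}\label{T:tori}
Let $n\geq4$. The torus $T^n$ carries smooth Riemannian metrics $g_w$, depending continuously on an arbitrary function $w\in C_c^\infty(0,1)$ of sufficiently small supremum norm, such that:
\begin{enumerate}
\item[(i)] all $g_w$ are $(n-4)$-curvature homogeneous, with one and the same model;
\item[(ii)] no $g_w$ is locally homogeneous;
\item[(iii)] $g_w$ and $g_{w'}$ are isometric only if $w=w'$.
\end{enumerate}
The model is that of a left-invariant metric on a solvable Lie group.
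\end{thm}

Thus Gromov's conjecture fails in every dimension $n\geq4$, and no fixed number of derivatives detects homogeneity in all dimensions, even on compact manifolds. The order $n-4$ is within two of the best possible:

\begin{thm}\label{T:bound}
Every $(n-1)$-curvature homogeneous Riemannian $n$-manifold is locally homogeneous. Consequently, $n-3\leq k_n\leq n-1$ for all $n\geq4$.
\end{thm}

The proof of Theorem \ref{T:bound} uses prolongation much as in the work of Kruglikov and The \cite{KT1,KT2} on symmetries of parabolic geometries. They place the isotropy inside the annihilator of the curvature, show by commuting derivatives that successive graded pieces are related by prolongation, and then use an extremal weight vector to rule out certain pieces. Analogous steps apply to Singer's chain. The long chains in $\fso(n)$ are then excluded, which gives Theorem \ref{T:bound}. Theorem \ref{T:tori} uses the fact that the part of the connection lying in the annihilator is invisible to the next derivative of curvature, so it can be varied freely.

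Section \ref{S:prolong} establishes the prolongation property. Theorems \ref{T:tori} and \ref{T:bound} are proved in Sections \ref{S:tori} and \ref{S:bound}. Section \ref{S:discussion} discusses what remains open and gives a $1$-curvature homogeneous, non-homogeneous metric in dimension four, which conflicts with a statement in the literature. Appendix \ref{S:length} collects facts on chains in compact Lie algebras.

\medskip

{\bf Conventions:} Manifolds are smooth and connected, and $V=\bbR^n$ with $n\geq2$. For a subspace $W\subset V$, the algebra $\fso(W)\subset\fso(V)$ acts trivially on $W^\perp$. Irreducibility refers to real representations unless stated otherwise. We write $a\wedge b$ for the endomorphism $z\mapsto\langle a,z\rangle b-\langle b,z\rangle a$.

\section{Annihilators of curvature and prolongation}\label{S:prolong}

\subsection{Singer's chain}

Fix an orthonormal frame at a point of $M$. Let $\rho_j\in(V^*)^{\otimes(j+4)}$ represent $\nabla^jR$ in this frame, with the derivative slots written first, and let $\iota_X$ denote contraction in the first slot. Put $\fg_{-1}=\fso(V)$ and
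\[
\fg_j=\{A\in\fso(V)\mid A\cdot\rho_0=\dots=A\cdot\rho_j=0\},\qquad j\geq0.
\]
Let $\fm_j$ be the orthogonal complement of $\fg_j$ in $\fg_{j-1}$. It is a $\fg_j$-module.

\begin{thm}[Singer \cite{Sin}; see \cite{NT} for the local version]\label{T:Singer}
If $M$ is $(j+1)$-curvature homogeneous and $\fg_j=\fg_{j+1}$, then $M$ is locally homogeneous.
\end{thm}

The case $j=-1$ is that of constant curvature.

\subsection{The prolongation property}

Suppose that $\nabla^iR$ has constant components in a local orthonormal frame field with connection form $\Gamma$. Then
\begin{equation}\label{E:der}
\iota_X\rho_{i+1}=\Gamma(X)\cdot\rho_i .
\end{equation}
If $M$ is $j$-curvature homogeneous, the frames in which the curvature and its first $j$ derivatives equal $\rho_0,\dots,\rho_j$ form a smooth principal subbundle. Take a local section through our frame. Let $\Gamma\in V^*\otimes\fso(V)$ be its connection form at the given point, and let $\Gamma_j\in V^*\otimes\fm_j$ be the orthogonal projection of $\Gamma$.

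\begin{prop}\label{P:prolong}
Let $M$ be $j$-curvature homogeneous, $j\geq0$.
\begin{enumerate}
\item[(a)] The formula $\iota_X\varphi(T)=T(X)\cdot\rho_j$ defines an injective $\fg_j$-equivariant map $\varphi$ on $V^*\otimes\fm_j$, and $A\cdot\rho_{j+1}=\varphi(A\cdot\Gamma_j)$ for $A\in\fg_j$. In particular, $\fg_{j+1}$ is the annihilator of $\Gamma_j$ in $\fg_j$.
\item[(b)] Let $q$ lie in the $\fg_j$-module generated by $\fg_j\cdot\rho_{j+1}$. Then $q$ is symmetric in its $j+1$ derivative slots, is an algebraic curvature tensor in the last four, satisfies the second Bianchi identity, and $\iota_Xq\in\fm_j\cdot\rho_j$ for all $X\in V$.
\end{enumerate}
\end{prop}

\begin{proof}
An element of $\fm_j$ annihilating $\rho_j$ lies in $\fg_j$ and so is zero. Hence $\varphi$ is injective, and it is clearly equivariant. For $A\in\fg_j$ and $i\leq j$, equation \eqref{E:der} gives
\[
\iota_X(A\cdot\rho_{i+1})=\bigl([A,\Gamma(X)]-\Gamma(AX)\bigr)\cdot\rho_i=(A\cdot\Gamma)(X)\cdot\rho_i .
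\]
The left side vanishes for $i<j$, so $(A\cdot\Gamma)(X)\in\fg_{j-1}$. Its $\fm_j$-component is $(A\cdot\Gamma_j)(X)$, and the case $i=j$ proves (a).

By the Ricci identity, interchanging two adjacent derivative slots changes $\rho_{j+1}$ by an equivariant expression in $\rho_0,\dots,\rho_{j-1}$. This expression is annihilated by $A\in\fg_j$, so $A\cdot\rho_{j+1}$ is symmetric in the derivative slots. It inherits the curvature symmetries and the Bianchi identity from $\rho_{j+1}$, and its contractions lie in $\fm_j\cdot\rho_j$ by (a). All these conditions are linear and $\fg_j$-invariant, which proves (b).
\end{proof}

\begin{remark}
The spaces $\fs_j=\fm_j\cdot\rho_j$ thus satisfy $\iota_V\fs_{j+1}\subset\fs_j$. This is the counterpart of the inclusion $[\fs_{j+1},\fg_{-1}]\subset\fs_j$ for graded symmetry algebras in \cite{KT1,KT2}.
\end{remark}

\section{Non-homogeneous metrics on tori}\label{S:tori}

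\subsection{Frenet metrics}

Let $N=n-1\geq3$ and let $e_1,\dots,e_N$ be the standard basis of $\bbR^N$. Take constants $\kappa_1,\dots,\kappa_{N-2}>0$ with $\kappa_1\neq N-1$, and an arbitrary smooth function $\kappa_{N-1}=\kappa(t)$. Put
\begin{equation}\label{E:SK}
S=\id-N\,e_1e_1^{\top},\qquad K(t)=\sum_{i=1}^{N-1}\kappa_i\,e_i\wedge e_{i+1}.
\end{equation}
Note that $\tr S=0$. Solve $E'=(S+K)E$ with $E(0)=\id$, and consider on $\bbR\times\bbR^N$ the metric
\begin{equation}\label{E:metric}
g=dt^2+|E(t)\,dy|^2 .
\end{equation}
For constant $\kappa$ this is a left-invariant metric on the solvable group $\bbR\ltimes\bbR^N$, close to those of \cite{Meu}.

Identify $X\in\bbR^N$ with the vector field $E(t)^{-1}X$ on the slices, and put $e_0=\partial_t$. Then $e_0,\dots,e_N$ is an orthonormal frame, with $[X,Y]=0$ and $[e_0,X]=-(S+K)X$. The connection form is
\begin{equation}\label{E:conn}
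\Gamma(e_0)=-K,\qquad\Gamma(X)=e_0\wedge SX,
\end{equation}
since this form is skew and torsion-free. The curvature is determined by
\begin{equation}\label{E:curv}
\begin{gathered}
R(X,Y)Z=\langle SX,Z\rangle SY-\langle SY,Z\rangle SX,\\
R(X,e_0)e_0=([K,S]-S^2)X,
\end{gathered}
\end{equation}
where $[K,S]=-N\kappa_1(e_1e_2^{\top}+e_2e_1^{\top})$.

\begin{lemma}\label{L:Frenet}
The metric \eqref{E:metric} is $(n-4)$-curvature homogeneous, with a model independent of $\kappa$. Every local isometry between two such metrics, with the same constants, preserves $\pm dt$ and the function $|\kappa|$.
\end{lemma}

\begin{proof}
Let $\fh_j=\fso(\operatorname{span}\{e_{j+3},\dots,e_N\})$. We show by induction on $j\leq N-3=n-4$ that $\rho_j$ is constant, independent of $\kappa$, and annihilated by $\fh_j$. For $j=0$ this follows from \eqref{E:curv}.

Assume it for some $j\leq N-4$. Let $\Gamma'$ be obtained from \eqref{E:conn} by deleting the terms of $K$ with $i\geq j+3$. These terms lie in $\fh_j$, so \eqref{E:der} gives $\iota_X\rho_{j+1}=\Gamma'(X)\cdot\rho_j$. The tensor $\Gamma'$ is constant, independent of $\kappa$, and annihilated by $\fh_{j+1}$. Hence the same holds for $\rho_{j+1}$.

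By \eqref{E:curv}, the Ricci endomorphism is $-N(N-1)$ on $e_0$ and $[K,S]$ on $\bbR^N$. The eigenvalues of $[K,S]$ are $\pm N\kappa_1$ and $0$. As $\kappa_1\neq N-1$, the metric determines $\pm e_0$. Next, $\nabla e_0=S$ on $e_0^\perp$, and its simple eigenvalue determines $\pm e_1$. The Frenet equations
\[
\nabla_{e_0}e_i=\kappa_{i-1}e_{i-1}-\kappa_ie_{i+1}\qquad(\kappa_0=0)
\]
now determine $\pm e_2,\dots,\pm e_{N-1}$ and finally $|\kappa|$.
\end{proof}

\subsection{A periodic solution}

To pass to a compact quotient, we need $E$ to be periodic. We first arrange this with constant $\kappa$. The next lemma is a version of the Schwarz form from stability theory \cite{Sch}.

\begin{lemma}\label{L:periodic}
There are constants $\kappa_1,\dots,\kappa_{N-1}>0$, with $\kappa_1>N-1$, such that $A=S+K$ satisfies $e^{2\pi A}=\id$.
\end{lemma}

\begin{proof}
Choose a real $N\times N$ skew-symmetric matrix $A$ with distinct eigenvalues $\sqrt{-1}\,\omega_a$, where $\omega_a\in\bbZ$ and $\sum\omega_a^2>N(N-1)^2$. Choose a real linear form $b$ that vanishes on no complex eigenvector of $A$. Then
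\[
(z,z')=\int_0^\infty e^{-2t}\,b(e^{tA}z)\,b(e^{tA}z')\,dt
\]
is a new inner product, and integration by parts gives
\[
(Az,z')+(z,Az')=2(z,z')-b(z)b(z').
\]
So the symmetric part of $A$ for this product is the identity minus a positive operator of rank one. As $\tr A=0$, it equals $S=\id-Ne_1e_1^\top$ for a unit vector $e_1$.

Let $K$ be the skew part. The orthogonal complement of $e_1,Ke_1,K^2e_1,\dots$ is $K$-invariant, and $A=\id+K$ on it. It must be zero, because $A$ has imaginary spectrum. Applying Gram--Schmidt to $e_1,Ke_1,\dots$ therefore brings $K$ to the form \eqref{E:SK} with all $\kappa_i>0$. Finally, $\tr A^2=-\sum\omega_a^2$ and $\tr A^3=0$ give
\[
3N\kappa_1^2=N^3-N+3\sum\omega_a^2,
\]
so $\kappa_1>N-1$.
\end{proof}

\begin{example}
For $n=4$ only $\kappa_1\neq2$ is needed, and one can take $\kappa_1^2=10/3$, $\kappa_2^2=2/3$. The eigenvalues of $A$ are then $0,\pm\sqrt{-1}$.
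\end{example}

\subsection{Closing up the deformations}

We now prove Theorem \ref{T:tori} by a standard device of control theory. Fix constants as in Lemma \ref{L:periodic}, call the last one $c$, and let $\kappa=c+u(t)$. Put
\[
J(t)=e^{-tA}(e_{N-1}\wedge e_N)e^{tA},\qquad F(t)=e^{-tA}E(t).
\]
Then $J$ is $2\pi$-periodic, and
\begin{equation}\label{E:control}
F'=u(t)J(t)F,\qquad F(0)=\id .
\end{equation}
Suppose that $u$ has period $L\in2\pi\bbZ$ and $F(L)=\id$. Then $E$ is $L$-periodic, and \eqref{E:metric} descends to the torus $(\bbR/L\bbZ)\times(\bbR^N/\bbZ^N)$.

The solution $F$ lies in the connected Lie group $G$ whose Lie algebra is generated by all $J(\tau)$. By the orbit theorem \cite{Sus}, some finite product
\[
\Psi(s)=\exp(s_rJ(\tau_r))\cdots\exp(s_1J(\tau_1))
\]
is a submersion to $G$ at some point $s=s^0$. This is an open condition, so we may assume that all $s_i^0\neq0$. Append the same factors in reverse order with opposite parameters, and repeat the whole product if necessary. We then also have $\Psi(s^0)=\id$ and $r\geq3$.

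Choose $t_i\equiv\tau_i \pmod{2\pi}$ and $L\in2\pi\bbZ$ with $2<t_1<\dots<t_r<L-1$, such that the $r$ gaps between consecutive points $t_i$ on $\bbR/L\bbZ$ have pairwise distinct lengths. Let $\beta$ be a smooth even function with support $[-1,1]$ and integral $1$, strictly decreasing on $[0,1]$. On $[0,L]$, set
\[
u(t)=w(t)+\sum_{i=1}^r\frac{s_i}{\epsilon}\,\beta\Bigl(\frac{t-t_i}{\epsilon}\Bigr),
\]
where $w$ is supported in $[0,1]$. Across the $i$-th bump, the substitution $t=t_i+\epsilon\sigma$ turns \eqref{E:control} into
\[
dF/d\sigma=s_i\beta(\sigma)J(\tau_i+\epsilon\sigma)F .
\]
Hence $F(L)\in G$ is a smooth function of $(\epsilon,s,w)$ near $(0,s^0,0)$, with $w$ in the Banach space $C^0[0,1]$. At $\epsilon=0$, $w=0$ it equals $\Psi(s)$. The implicit function theorem gives $s=s(\epsilon,w)$ near $s^0$ with $F(L)=\id$.

Fix a small $\epsilon>0$ for which all bumps have height greater than $2c+1$ in absolute value. For small $w\in C_c^\infty(0,1)$ with $|w|<\min(1,c)$, extend $u$ periodically and let $g_w$ be the resulting metric on the torus. Lemma \ref{L:Frenet} gives (i), with the model of the left-invariant metric $u=0$. It also gives (ii), because $|\kappa|$ is not constant.

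By the same lemma, an isometry from $g_w$ to $g_{w'}$ induces a map $t\mapsto\pm t+\mathrm{const}$ of $\bbR/L\bbZ$ matching the two functions $|\kappa|$. For both metrics, the set $\{|\kappa|>c+1\}$ consists of $r$ intervals centred at the $t_i$. So this map permutes the $t_i$. Since $r\geq3$ and the gaps are distinct, it is the identity. Therefore $c+w=c+w'$, which proves (iii).\qed

\section{Homogeneity is determined at order $n-1$}\label{S:bound}

\subsection{Formulation of the main estimate}

\begin{thm}\label{T:chain}
If $M$ is $k$-curvature homogeneous and $\fso(V)\supsetneq\fg_0\supsetneq\dots\supsetneq\fg_k$, then $k\leq n-2$.
\end{thm}

This implies Theorem \ref{T:bound}. Indeed, if $M$ is $(n-1)$-curvature homogeneous, then $\fg_j=\fg_{j+1}$ for some $-1\leq j\leq n-2$, and Theorem \ref{T:Singer} applies. The lower bound $k_n\geq n-3$ is Theorem \ref{T:tori}.

Let $l(\fg)$ be the maximal length of a strictly decreasing chain of subalgebras of a compact Lie algebra $\fg$ (see Appendix \ref{S:length}). We shall correct $l$ so that it takes the value $n-1$ on $\fso(V)$ and still decreases along Singer's chain.

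\begin{defn}
A \emph{block} of $\fg\subset\fso(V)$ is a $\fg$-invariant subspace $W$ with $\dim W\geq4$ and $\fso(W)\subset\fg$. Set
\[
\Phi(\fg)=l(\fg)-\sum_{W\text{ block}}\lfloor\tfrac14\dim W\rfloor .
\]
\end{defn}

Distinct blocks are orthogonal, and each $\fso(W)$ is an ideal of $\fg$. It contributes $\dim W-1$ to $\Phi(\fg)$. In particular, $\Phi\geq0$.

\subsection{Prolongation-rigidity of blocks}

The following is the geometric core of the proof.

\begin{prop}\label{P:rigid}
Let $M$ be $j$-curvature homogeneous, $j\geq0$, and let $W$ be a block of $\fg_j$. If $\fg_{j+1}\cap\fso(W)$ acts irreducibly on $W$, then $\fso(W)\subset\fg_{j+1}$.
\end{prop}

\begin{proof}
As $\fm_j\perp\fso(W)$, we have $\fm_j\subset(W\otimes W^\perp)\oplus\Lambda^2W^\perp$. So, as an $\fso(W)$-module, $\fm_j$ is a sum of copies of $\bbR$ and $W$. Hence $V^*\otimes\fm_j$ is a sum of copies of $\bbR$, $W$, $S^2_0W$ and $\Lambda^2W$.

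An irreducible subalgebra of $\fso(W)$ annihilates no nonzero element of $W$ or $S^2_0W$. By Proposition \ref{P:prolong}(a), the components of $\Gamma_j$ of these two types vanish. Thus the $\fso(W)$-module $Q$ generated by $\fso(W)\cdot\rho_{j+1}$ contains only irreducible summands of $\Lambda^2W$. We must show that $Q=0$.

Suppose otherwise, and complexify. Denote the nonzero weights of $W$ by $\pm\varepsilon_i$. Then $Q$ contains a highest weight vector $q\neq0$ of weight $\varepsilon_1+\varepsilon_2$. (If $\dim W=4$, we may have to change the sign of $\varepsilon_2$.) This vector is annihilated by the subalgebra $\fsl_2$ with roots $\pm(\varepsilon_1-\varepsilon_2)$.

Write $V_\bbC=P\oplus Z$, where $P$ is the plane with weights $-\varepsilon_1,-\varepsilon_2$ and $Z$ is the sum of the other weight spaces. Under $\fsl_2$, the plane $P$ is the standard module, while $Z$ is a sum of standard and trivial modules. If $X$ has weight $\lambda$, then $\iota_Xq$ has weight $\lambda+\varepsilon_1+\varepsilon_2$. By Proposition \ref{P:prolong}(b), $\iota_Xq$ lies in a module whose only weights are $0$ and $\pm\varepsilon_i$. Hence $\iota_Xq=0$ for all $X\in Z$, and by symmetry $q$ vanishes whenever a derivative slot lies in $Z$.

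The second Bianchi identity now gives, for $z,z'\in Z$ and arbitrary $X,Y$,
\[
q(\dots;z,z',\cdot,\cdot)=0,\qquad q(\dots,X;Y,z,\cdot,\cdot)=q(\dots,Y;X,z,\cdot,\cdot).
\]
The same holds for the last pair of slots, by the pair symmetry of curvature tensors. So $q$ is determined by its components with two, one or no curvature slots in $Z$. These lie respectively in
\[
S^{j+3}P^*\otimes Z^*\otimes Z^*,\qquad S^{j+2}P^*\otimes Z^*\otimes\Lambda^2P^*,\qquad S^{j+1}P^*\otimes(\Lambda^2P^*)^{\otimes2}.
\]
In each product, the symmetric power has $\fsl_2$-highest weight $j+3$, $j+2$, $j+1$, and the remaining factor has highest weights at most $2$, $1$, $0$. None of the three contains a nonzero $\fsl_2$-invariant. Hence $q=0$, a contradiction.
\end{proof}

\subsection{Monotonicity of $\Phi$}

\begin{lemma}\label{L:Phi}
Let $W_1,\dots,W_p\subset V$ be mutually orthogonal subspaces of dimension at least $4$, and let $\fk\subset\bigoplus\fso(W_i)$ be a subalgebra. Then $\Phi(\fk)\leq\sum(\dim W_i-1)$. If equality holds, then $\fk\cap\fso(W_i)$ is irreducible on $W_i$ for every $i$.
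\end{lemma}

\begin{proof}
Decompose each $W_i$ into $\fk$-irreducible summands $U$, and let $\fk_U\subset\fso(U)$ be the image of $\fk$. Every block of $\fk$ is one of these summands. For a simple ideal $\fs\subset\fk$, let $\nu(\fs)$ be the number of summands on which it acts nontrivially. Define
\[
\gamma(U)=\dim\fz(\fk_U)+\sum_{\fs\cdot U\neq0}\frac{l(\fs)}{\nu(\fs)}-\delta(U),
\]
where $\delta(U)=\lfloor\frac14\dim U\rfloor$ if $U$ is a block and $\delta(U)=0$ otherwise. By additivity of $l$, we have $\Phi(\fk)\leq\sum\gamma(U)$, with equality only if $\fz(\fk)=\bigoplus\fz(\fk_U)$. We claim that $\gamma(U)\leq m-1$, where $m=\dim U$.
\begin{itemize}
\item If $U$ is a block, then $\gamma(U)=m-1$.
\item If $\fk_U\neq\fso(U)$ or $m\leq3$, then $\gamma(U)\leq l(\fk_U)\leq m-1$ by Lemma \ref{L:irr} and Table \ref{F:length}. Equality requires $\nu(\fs)=1$ for every $\fs$ acting on $U$.
\item If $\fk_U=\fso(U)$, $m\geq4$, and $U$ is not a block, then some $\fs$ acting on $U$ has $\nu(\fs)\geq2$. For $m\geq5$ this gives $\gamma(U)\leq\frac12l(\fso(m))<m-1$. For $m=4$ it gives $\gamma(U)\leq3$, with equality only if the other factor $\fsu(2)$ acts on $U$ alone.
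\end{itemize}
Thus $\Phi(\fk)\leq\sum(\dim U-1)\leq\sum(\dim W_i-1)$. If equality holds, the summands are the $W_i$ themselves. In the first two cases $\fk\cap\fso(U)=\fk_U$. In the third, $\fk\cap\fso(U)$ contains a factor $\fsu(2)\subset\fso(4)$, which is irreducible on $\bbR^4$.
\end{proof}

\begin{cor}\label{C:drop}
If $M$ is $j$-curvature homogeneous, $j\geq0$, and $\fg_{j+1}\neq\fg_j$, then $\Phi(\fg_{j+1})<\Phi(\fg_j)$.
\end{cor}

\begin{proof}
Let $W_i$ be the blocks of $\fg_j$. Put $\fb=\bigoplus\fso(W_i)$ and $\fk=\fb\cap\fg_{j+1}$. Since $\fk$ is an ideal of the compact algebra $\fg_{j+1}$, so is $\fso(U)$ for every block $U$ of $\fk$. Hence each block of $\fk$ is a block of $\fg_{j+1}$. Using Lemma \ref{L:Phi}, we obtain
\[
\Phi(\fg_{j+1})\leq l(\fg_{j+1}/\fk)+\Phi(\fk)\leq l(\fg_j/\fb)+\sum(\dim W_i-1)=\Phi(\fg_j).
\]
Suppose that equality holds. Then $\fg_{j+1}/\fk=\fg_j/\fb$, and each $\fg_{j+1}\cap\fso(W_i)$ is irreducible on $W_i$. Proposition \ref{P:rigid} gives $\fb\subset\fg_{j+1}$, so $\fg_{j+1}=\fg_j$.
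\end{proof}

\subsection{Proof of Theorem \ref{T:chain}}

Corollary \ref{C:drop} gives $k\leq\Phi(\fg_0)$. For $n\leq3$ we have $\Phi(\fg_0)\leq n-2$, so let $n\geq4$. Lemma \ref{L:Phi} with $W_1=V$ gives $\Phi(\fg_0)\leq n-1$, and it remains to exclude $k=n-1$.

In that case $\Phi(\fg_j)=n-1-j$ for all $0\leq j\leq k$. Moreover, $\fg_0$ is irreducible, with $l(\fg_0)=n-1$. By Lemma \ref{L:irr}, either $\fg_0=\fu(r)$ with $n=2r$, or $n=8$ and $\fg_0$ is $\fspin(7)$ or $\fsp(2)\oplus\fsp(1)$.

In each case $-\id$ is central in the connected group of $\fg_0$, so it lies in every maximal torus. The tensor $\rho_1$ has odd order, and it is nonzero because $\fg_1\neq\fg_0$. Hence the connected group of $\fg_1$ does not contain $-\id$.
\begin{itemize}
\item In the two exceptional cases, $\fg_1$ then has rank at most $2$. So $l(\fg_1)\leq5<n-2$, a contradiction.
\item If $\fg_0=\fu(r)$, then $\fg_1$ meets the centre trivially and so embeds in $\fsu(r)$. As $l(\fg_1)\geq2r-2=l(\fsu(r))$, we get $\fg_1=\fsu(r)$. Now $\fm_1$ is the trivial one-dimensional module. By Proposition \ref{P:prolong}(a), $\fg_2$ is the annihilator $\fsu(r-1)$ of a nonzero covector. So $l(\fg_2)=n-4<n-3$, a contradiction.
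\end{itemize}
This completes the proof of Theorem \ref{T:chain}, and hence of Theorem \ref{T:bound}.\qed

\section{Discussion and outlook}\label{S:discussion}

\subsection{Dimension four}

Theorem \ref{T:tori} answers Gilkey's question for $n\geq5$. A positive answer is recorded in \cite{BMMT} for $n=3$ and $n=4$; the latter case goes back to \cite{SSV}. The next example is incompatible with the four-dimensional statement. We have not located the source of the discrepancy, so we give the full verification. Nothing above depends on it.

Let $H^3$ be the hyperboloid $\langle x,x\rangle=-1$, $x_0>0$, in Minkowski space $\bbR^{1,3}$. Put $\xi(t)=(1,\cos t,\sin t,0)$ and $f(x,t)=-1/\langle x,\xi(t)\rangle>0$.

\begin{prop}
The complete metric $g_{H^3}+f^2dt^2$ on $H^3\times S^1$ is $1$-curvature homogeneous and is not locally homogeneous.
\end{prop}

\begin{proof}
The projection to $H^3$ is proper and does not increase distances, so the metric is complete. An orthonormal frame is given by $e_0=f^{-1}\partial_t$ and the following vectors tangent to $H^3$:
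\[
e_1=f\xi-x,\qquad e_2=f^{-1}\partial_te_1=\xi'+\frac{f_t}{f}\,\xi,\qquad e_3=(0,0,0,1)+fx_3\,\xi .
\]
On each slice, $e_1=\operatorname{grad}\log f$. For $X$ tangent to $H^3$, we find
\begin{align*}
\nabla_Xe_0&=0,&\nabla_Xe_1&=-X+\langle X,e_1\rangle e_1,\\
\nabla_{e_0}e_0&=-e_1,&\nabla_{e_0}e_1&=e_0+e_2 .
\end{align*}
The slices are totally geodesic of curvature $-1$, and
\[
R(X,e_0)e_0=-f^{-1}\nabla_X\operatorname{grad}f=X-2\langle X,e_1\rangle e_1 ,
\]
where the gradient is again taken on the slice. Thus $R$ is a fixed expression in the metric, $e_0$ and $e_1$. Since $\nabla e_0$ and $\nabla e_1$ have constant components, so do $R$ and $\nabla R$.

The Ricci eigenvalues on $e_0,\dots,e_3$ are $1,-3,-1,-1$. Hence the metric determines $\pm e_0$ and $\pm e_1$, then $\pm e_2$ through $\nabla_{e_0}e_1$, and finally $\pm e_3$. The absolute value of
\[
\langle\nabla_{e_0}e_2,e_3\rangle=f^{-1}\langle\xi'',e_3\rangle=-x_3
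\]
is therefore a local invariant, and it is not constant.
\end{proof}

\subsection{The exact order}

We have not determined $k_n$ exactly: Theorem \ref{T:bound} leaves the values $n-3$, $n-2$, $n-1$. The last example shows that $k_4\geq2$, so the lower bound is not attained in every dimension. Proposition \ref{P:rigid} uses only the linear consequences of the Ricci and Bianchi identities, and the nonlinear ones may close the gap.

For a locally homogeneous manifold, the least $j\geq0$ with $\fg_j=\fg_{j+1}$ is called its \emph{Singer invariant}. Theorem \ref{T:chain} bounds it by $n-2$.

\subsection{Restricted forms of Gromov's conjecture}

Our deformations require $n\geq4$ and take place on tori. They leave open whether finite-dimensionality holds for compact $3$-manifolds, or for compact simply connected manifolds.

\appendix

\section{Lengths of compact Lie algebras}\label{S:length}

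We use the following results of \cite{BLS}. The length is additive: $l(\fg)=l(\fb)+l(\fg/\fb)$ for an ideal $\fb$. For an abelian algebra it equals the dimension. The remaining values are in Table \ref{F:length}. By definition, a proper subalgebra has strictly smaller length.

\begin{table}[h]
\[
\begin{array}{|c||c|c|c|c|c|c|c|c|}\hline
\fg&\fsu(r)&\fsp(r)&\fso(m)&G_2&F_4&E_6&E_7&E_8\\ \hline
l(\fg)&2r-2&3r-1&m+\lfloor m/4\rfloor-1&5&11&13&17&20\\ \hline
\end{array}
\]
\caption{Lengths of compact Lie algebras}\label{F:length}
\end{table}

\begin{lemma}\label{L:irr}
Let $\fk\subsetneq\fso(m)$ be irreducible on $\bbR^m$. Then $l(\fk)\leq m-1$. Equality holds only for $\fu(m/2)$ and, when $m=8$, for $\fspin(7)$ and $\fsp(2)\oplus\fsp(1)$.
\end{lemma}

\begin{proof}
If $\fk$ preserves a complex structure, then $\fk\subset\fu(m/2)$, which has length $m-1$. Otherwise $\bbC^m$ is an irreducible complex module and $\fk$ is semisimple.

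Suppose that $\fk$ is not simple. Then $\bbC^m$ is a tensor product of two modules of dimensions $d_1\leq d_2$, both orthogonal or both symplectic. In the orthogonal case $d_1\geq3$ and $\fk\subset\fso(d_1)\oplus\fso(d_2)$, so
\[
l(\fk)\leq\tfrac54(d_1+d_2)-2<d_1d_2-1 .
\]
In the symplectic case $\fk\subset\fsp(d_1/2)\oplus\fsp(d_2/2)$, so $l(\fk)\leq\frac32(d_1+d_2)-2$. This is less than $d_1d_2-1$ unless $(d_1,d_2)$ is $(2,2)$ or $(2,4)$. The first pair gives $\fk=\fso(4)$, which is excluded. The second gives $l(\fk)\leq7$, with equality only for $\fsp(2)\oplus\fsp(1)$.

Suppose that $\fk$ is simple. A proper subalgebra of maximal rank in $\fso(m)$ is reducible or preserves a complex structure, so $m\geq2\operatorname{rank}\fk+2$. This gives $l(\fk)\leq m-2$ for $\fk=\fsu(r)$. For the other types, we use the smallest dimensions of irreducible modules, omitting the standard module of $\fsp(r)$ and those with image $\fso(m)$:
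\begin{itemize}
\item $m\geq10$ for $\fsp(2)$, and $m\geq2r^2-r-1$ for $\fsp(r)$ with $r\geq3$;
\item $m\geq8$ for $\fso(7)$, and $m\geq28$ for $\fso(8)$;
\item $m\geq\min\{\binom p2,2^{\lfloor(p-1)/2\rfloor}\}$ for $\fso(p)$ with $p\geq9$;
\item $m\geq7,26,27,56,248$ for $G_2,F_4,E_6,E_7,E_8$ respectively.
\end{itemize}
By Table \ref{F:length}, $l(\fk)\leq m-2$ in all these cases except the $8$-dimensional spin module of $\fso(7)$, for which $l(\fk)=m-1$.
\end{proof}

\end{document}
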